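# Pełczyński's uniqueness problem for type II von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ and $F$ be separable symmetric function spaces. We prove that over any factor $\mathcal M$ of type $\mathrm{II}_1$ or $\mathrm{II}_\infty$, the Banach spaces $E(\mathcal M)$ and $F(\mathcal M)$ are isomorphic only if they coincide. No condition is imposed on the isomorphism or on the geometry of the spaces. This follows from a rigidity theorem for complemented embeddings into symmetric spaces over arbitrary semifinite algebras. Among atomless algebras with finite trace and separable predual, uniqueness holds for all separable $E$ exactly when the algebra is not of type I. Separability of $E$ cannot be dropped.

## 1. Introduction

Throughout, $(\mathcal M,\tau)$ and $(\mathcal N,\nu)$ are von Neumann algebras with faithful normal semifinite traces, and $\mu(x)=(\mu_t(x))_{t>0}$ is the singular value function. A symmetric Banach function space $E$ on $(0,\infty)$ defines the space $E(\mathcal M)=\{x:\mu(x)\in E\}$, with norm $\|x\|_E=\|\mu(x)\|_E$.

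Let $E_0$ be the restriction of $E$ to $(0,1)$, and let $E_\infty$ be the sequence space spanned by the functions $1_{[n-1,n)}$. Equality of spaces means equality of sets with equivalent norms, so $E=F$ if and only if $E_0=F_0$ and $E_\infty=F_\infty$. The space $E(\mathcal M)$ depends only on $E_0$ if $\tau(1)<\infty$, and only on $E_\infty$ if $\mathcal M=B(\ell_2)$.

The uniqueness problem asks whether the Banach space $E(\mathcal M)$ determines $E$.

### Previous results

For commutative algebras the answer is no. The uniqueness theorems of Johnson, Maurey, Schechtman and Tzafriri [JMST] and of Kalton [K] have an exceptional case, in which the Haar system is equivalent to a disjoint sequence. Pełczyński's universal space has many symmetric structures [LT].

For $B(\ell_2)$ the question was posed by Pełczyński in 1979. After partial results of Arazy [A], it was recently answered affirmatively for all separable ideals by Guo and Huang [GH].

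For type II algebras, the general results known to us require special maps. Surjective isometries are treated in [HS, FGHS]. Fang, Huang, Kudaybergenov and Xu [FHKX] consider Calkin spaces over atomless algebras with finite trace. They obtain inclusion from a nonzero normal disjointness-preserving map, and equality from a positive surjective isometry between strictly monotone norms. Arbitrary isomorphisms have been studied for special families, such as the $L_p$-spaces [HRS].

There are also nontrivial isomorphisms between spaces over different algebras. Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor, and let $Z_E^2$ be the space with $(Z_E^2)_0=E_0$ and $(Z_E^2)_\infty=\ell_2$. Huang, Sukochev and Zanin [HSZ] proved that $E(\mathcal R)\simeq Z_E^2(\mathcal R\bar\otimes B(\ell_2))$ if $E_0$ and its Köthe dual have the Kruglov property. This answers a noncommutative version of a question of Mityagin.

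### New results

**Theorem A.** *Let $E,F$ be separable symmetric spaces. Suppose that $F(\mathcal M)$ is isomorphic to a complemented subspace of $E(\mathcal N)$.*

*(a) If $\mathcal M$ is atomless and is not a finite algebra of type I, then $F_0=L_2(0,1)$ or $F_0=E_0$.*

*(b) If $\mathcal M$ is not a finite algebra, then either $F_\infty=\ell_2$, or $\nu(1)=\infty$ and $F_\infty=E_\infty$.*

**Corollary B.** *Let $E,F$ be separable, let $\mathcal M,\mathcal N$ be factors, and suppose that $E(\mathcal M)\simeq F(\mathcal N)$. Then:*

| $\mathcal M$ | $\mathcal N$ | Conclusion |
|---|---|---|
| $\mathrm{II}_1$ | $\mathrm{II}_1$ | $E_0=F_0$ |
| $\mathrm{II}_\infty$ | $\mathrm{II}_\infty$ | $E=F$ |
| $\mathrm{I}_\infty$ | $\mathrm{I}_\infty$ | $E_\infty=F_\infty$ |
| $\mathrm{II}_1$ | $\mathrm{II}_\infty$ | $F=Z_E^2$ |
| $\mathrm{I}_\infty$ | $\mathrm{II}_1$ | $E_\infty=\ell_2$ and $F_0=L_2$ |
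| $\mathrm{I}_\infty$ | $\mathrm{II}_\infty$ | $E_\infty=F_\infty$ and $F_0=L_2$ |

*The first row also holds for all atomless algebras with finite trace that are not of type I. The second holds for all atomless algebras that are not finite.*

Thus Pełczyński's question has an affirmative answer over every semifinite factor. The third row is the theorem of [GH], which we do not use. The fourth row shows that the space found in [HSZ] is the only possible one.

In the finite-trace setting of [FHKX] we determine exactly which algebras have the uniqueness property.

**Theorem C.** *Let $\mathcal M$ be atomless with separable predual and $\tau(1)=1$. The implication*
$$E(\mathcal M)\simeq F(\mathcal M)\ \Longrightarrow\ E=F$$
*holds for all separable symmetric spaces $E,F$ on $(0,1)$ if and only if $\mathcal M$ is not of type I. If $\mathcal M$ is of type I, continuum many different separable $E$ give isomorphic spaces $E(\mathcal M)$.*

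**Proposition D.** *There are continuum many different nonseparable Marcinkiewicz spaces $E$ on $(0,1)$ for which the spaces $E(\mathcal R)$ are mutually isomorphic.*

We do not decide whether $E_\infty$ is determined when $\mathcal M$ is a finite algebra with infinite trace, such as $\mathcal R\bar\otimes\ell_\infty$.

The main tool is a moment inequality for the singular values of Gaussian operators, proved by adapting Fernique's rotation argument [Fe]. It shows that, unless $F$ is Hilbertian, the duality pairing of a complemented embedding cannot escape through many different scales. Here we compare a matrix with independent columns to a rank-one matrix. A related comparison, based on a different inequality, appears in [GH]. The remaining steps use splitting arguments in the tradition of Kadec–Pełczyński and [JMST].

## 2. Preliminaries

Write $E'$ for the Köthe dual, $\phi_E(t)=\|1_{(0,t)}\|_E$, and $\langle x,y\rangle=\nu(xy^*)$. We call a projection *finite* if its trace is finite. The following facts are standard [FK, DDP, LT].

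For separable $E$ we have $E(\mathcal N)^*=E'(\mathcal N)$ and $\phi_E(t)\phi_{E'}(t)=t$. The norms of $E$ and $E'$ are dual to each other, and we use this duality to extend them, with values in $[0,\infty]$, to all measurable functions. They are monotone under submajorization $\prec\prec$, and dilations are bounded for them. Moreover,
$$\mu_{u+t}(x+y)\le\mu_u(x)+\mu_t(y),\qquad
|\langle x,y\rangle|\le\int_0^\infty\mu(x)\mu(y)\le\|x\|_E\|y\|_{E'}.$$
If $p,q$ are projections with $\min(\nu(p),\nu(q))\le r$, then
$$\|pxq\|_1\le\phi_{E'}(r)\|x\|_E.\tag{1}$$

Let $(p_j)$ and $(q_j)$ each be a finite family of mutually orthogonal projections. Averaging $(\sum\varepsilon_j\theta_jp_j)(\sum\varepsilon_jx_j)(\sum\theta_jq_j)$ over all signs $\varepsilon_j,\theta_j$ gives
$$\Big\|\sum p_jx_jq_j\Big\|_E\le\operatorname{Ave}_\varepsilon\Big\|\sum\varepsilon_jx_j\Big\|_E.\tag{2}$$

Any separable symmetric spaces $G$ on $(0,1)$ and $H$ on $\mathbb N$ occur as $E_0$ and $E_\infty$. It suffices to take
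$$\|f\|_E=\|\mu(f)1_{(0,1)}\|_G+\Big\|\Big(\int_{n-1}^n\mu(f)\Big)_n\Big\|_H.$$

For $d\in\mathbb C^k$ let $|d|$ be the Euclidean norm, and put
$$\|d\|_{F,s}=\Big\|\sum_i d_i1_{[(i-1)s,is)}\Big\|_F,\qquad
\Delta(k,s)=\frac{\max_{|d|=1}\|d\|_{F,s}}{\min_{|d|=1}\|d\|_{F,s}}.$$
Conditional expectations are contractive, so $\|\cdot\|_{F,s}$ and $\|\cdot\|_{F',s}$ are dual for the pairing $s\sum d_i\bar c_i$. Hence
$$\min_{|d|=1}\|d\|_{F,s}\cdot\min_{|d|=1}\|d\|_{F',s}=\frac{s}{\Delta(k,s)}.\tag{3}$$

In Sections 3–5 we assume the hypothesis of Theorem A. Let $T:F(\mathcal M)\to E(\mathcal N)$ be the embedding, and let $S:F'(\mathcal M)\to E'(\mathcal N)$ be the adjoint of a bounded left inverse. For some $K\ge1$,
$$\|T\|\le K,\qquad\|S\|\le K,\qquad\langle Tx,Sy\rangle=\tau(xy^*).\tag{4}$$

We shall prove the two estimates $\|d\|_E\lesssim\|d\|_F$ and $\|d\|_{E'}\lesssim\|d\|_{F'}$ on suitable step functions. By duality and density, they give the required equality of spaces. The arguments for these estimates are symmetric under the exchange $(E,F,T)\leftrightarrow(E',F',S)$.

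## 3. Singular values of Gaussian operators

A *Gaussian operator* is a finite sum $A=\sum g_ia_i$, where $a_i\in(L_1+L_\infty)(\mathcal N)$ and the $g_i$ are independent standard real Gaussian variables. Put
$$\sigma_t(A)=\big(\mathbb E\,\mu_t(A)^2\big)^{1/2}.$$

**Lemma 1.** *There is a universal constant $C_0$ such that $\sigma(A)\prec\prec C_0\,\mathbb E\mu(A)$. In particular, $\|\sigma(A)\|_E\le C_0\mathbb E\|A\|_E$, and likewise for $E'$.*

*Proof.* Put $m(t)=4\mathbb E\mu_t(A)$, so that $\mathbb P(\mu_t(A)>m(t))\le1/4$. Let $A'$ be an independent copy of $A$. Then $U=(A+A')/\sqrt2$ and $V=(A-A')/\sqrt2$ are also independent copies of $A$. Since $U=\sqrt2A-V=\sqrt2A'+V$,
$$\mu_{u+t}(U)\le\sqrt2\min\{\mu_u(A),\mu_u(A')\}+\mu_t(V).$$
Therefore
$$\tfrac34\,\mathbb P\big(\mu_{u+t}(A)>\sqrt2\lambda+m(t)\big)\le\mathbb P\big(\mu_u(A)>\lambda\big)^2.$$
Let $P_n=\frac43\mathbb P(\mu_{nt}(A)>(2^n-1)m(t))$. Then $P_1\le1/3$ and $P_{n+1}\le P_n^2$. Replacing $t$ by $t/n$, we get
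$$\mathbb P\big(\mu_t(A)>\lambda_n\big)\le3^{-2^{n-1}},\qquad\lambda_n=2^nm(t/n).$$
Almost surely $\mu_t(A)\le\lambda_1+\sum_{n\ge1}\lambda_{n+1}1_{\{\mu_t(A)>\lambda_n\}}$. Taking $L_2$-norms gives
$$\sigma_t(A)\le2m(t)+\sum_{n\ge1}2^{n+1}3^{-2^{n-2}}\,m\Big(\frac t{n+1}\Big).$$
Integrate, and use $\int_0^tm(u/n)\,du\le n\int_0^tm(u)\,du$. The resulting numerical series converges. ∎

**Lemma 2.** *Let $A_1,\dots,A_k$ be jointly Gaussian operators in $E(\mathcal N)$, and let $B_1,\dots,B_k$ be jointly Gaussian operators in $E'(\mathcal N)$. Suppose that $\mathbb E\|\sum\pm A_j\|_E\le\alpha$ and $\mathbb E\|\sum\pm B_j\|_{E'}\le\beta$ for all signs. Let $I_1,\dots,I_k\subset(0,\infty)$ be disjoint Borel sets, and let $(p_j),(q_j)$ be as in (2). Then both*
$$\sum_j\int_{I_j}\sigma(A_j)\sigma(B_j)\qquad\text{and}\qquad\sum_j\int_0^\infty\sigma(p_jA_jq_j)\,\sigma(p_jB_jq_j)$$
*are at most $2C_0^2\alpha\beta$.*

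*Proof.* Put $A_\varepsilon=\sum\varepsilon_jA_j$. If $\varepsilon'$ differs from $\varepsilon$ only in position $j$, then $2\varepsilon_jA_j=A_\varepsilon-A_{\varepsilon'}$. Thus $2\sigma_{2t}(A_j)\le\sigma_t(A_\varepsilon)+\sigma_t(A_{\varepsilon'})$. Averaging gives
$$\sigma_{2t}(A_j)\le f(t):=\operatorname{Ave}_\varepsilon\sigma_t(A_\varepsilon)\quad\text{for all }j.$$
By Lemma 1, $\|f\|_E\le C_0\alpha$. Similarly $\sigma_{2t}(B_j)\le g(t)$ with $\|g\|_{E'}\le C_0\beta$. The first sum is at most $\int_0^\infty f(t/2)g(t/2)\,dt\le2C_0^2\alpha\beta$.

For the second sum, recall that disjoint sums preserve submajorization. By Lemma 1 and (2),
$$\Big\|\bigoplus_j\sigma(p_jA_jq_j)\Big\|_E\le C_0\,\mathbb E\Big\|\bigoplus_j\mu(p_jA_jq_j)\Big\|_E=C_0\,\mathbb E\Big\|\sum_jp_jA_jq_j\Big\|_E\le C_0\alpha.$$
The same holds for the $B_j$ in $E'$, and Hölder's inequality finishes the proof. ∎

Let $\mathbb M_k$ be the algebra of $k\times k$ matrices. A *$(k,s)$-grid* is a linear map $v:\mathbb M_k\to\mathcal M$ such that, for every $\lambda$, the function $\mu(v(\lambda))$ is the step function with steps of length $s$ formed by the singular values of $\lambda$. The *$j$-th Gaussian column* of $v$ is
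$$G_j=k^{-1/2}\sum_{a=1}^kg_{aj}\,v(e_{aj}),$$
where the $g_{aj}$ are independent standard real Gaussian variables. Set
$$\kappa=\kappa(k,s)=4C_0^2K^2\Delta(k,s)^{-1/2}.$$

**Lemma 3.** *Let $v$ be a random $(k,s)$-grid, independent of the $g_{aj}$. For nonrandom $I_j,p_j,q_j$ as in Lemma 2,*
$$\min_{j\le k}\mathbb E\int_{I_j}\mu(TG_j)\mu(SG_j)\le\kappa s,\qquad
\min_{j\le k}\mathbb E\,|\langle p_j(TG_j)q_j,SG_j\rangle|\le\kappa s.$$

*Proof.* First fix $v$. According to which assertion is being proved, let $w_j$ be
$$\int_{I_j}\sigma(TG_j)\sigma(SG_j)\qquad\text{or}\qquad\int_0^\infty\sigma(p_j(TG_j)q_j)\,\sigma(p_j(SG_j)q_j).$$
By Cauchy–Schwarz it suffices to bound $w=\min_j\mathbb E_vw_j$.

The number $w_j$ depends only on the separate laws of $TG_j$ and $SG_j$. In the second factor we may therefore replace $G_j$ by
$$G_j'=k^{-1/2}\sum_ag_{a1}v(e_{aj}),$$
which uses the same Gaussian vector for every $j$.

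Let $d\ge0$ with $|d|=1$, and let $\Xi=k^{-1/2}(g_{aj})$. We have $\sum\pm d_jG_j=v(\Xi\operatorname{diag}(\pm d_j))$, and $\mathbb E\|\Xi\|\le2$ by [DS, Theorem II.13]. On the other hand, $\sum\pm d_jG_j'$ is the image under $v$ of a rank-one matrix of norm $|\Xi e_1|$. Hence
$$\mathbb E\Big\|\sum\pm d_jG_j\Big\|_F\le2\|d\|_{F,s},\qquad\mathbb E\Big\|\sum\pm d_jG_j'\Big\|_{F'}\le\phi_{F'}(s).$$
Lemma 2, applied to $A_j=d_jTG_j$ and $B_j=d_jSG_j'$, gives
$$\sum_jd_j^2w_j\le4C_0^2K^2\phi_{F'}(s)\|d\|_{F,s}.$$
Average over $v$ and minimize over $d$. Together with the symmetric estimate, this yields
$$w\le4C_0^2K^2\phi_{F'}(s)\min_{|d|=1}\|d\|_{F,s},\qquad w\le4C_0^2K^2\phi_F(s)\min_{|d|=1}\|d\|_{F',s}.$$
Multiplying and using (3), we get $w^2\le\kappa^2s^2$. ∎

## 4. Proof of Theorem A(a)

We use the noncommutative Khintchine inequality of Lust-Piquard and Pisier [LPP]. It states that every finite sequence in $L_1(\mathcal N)$ has a decomposition $z_l=a_l+b_l$ with
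$$\Big\|\Big(\sum a_l^*a_l\Big)^{1/2}\Big\|_1+\Big\|\Big(\sum b_lb_l^*\Big)^{1/2}\Big\|_1\le c_1\operatorname{Ave}_\varepsilon\Big\|\sum\varepsilon_lz_l\Big\|_1,$$
where $c_1$ is universal. Call a finite sequence $(z_l)$ *$M$-controlled* if
$$\sum z_l^*z_l\le M,\qquad\sum z_lz_l^*\le M,\qquad\sum\|z_l\|_2^2\le M.$$
This property passes to $(pz_lq)$ for any projections $p,q$.

**Lemma 4.** *Suppose that $\operatorname{Ave}_\varepsilon\|\sum\varepsilon_lz_l\|_1\le D$, and let $\theta>0$. There are projections $p,q$ with $\nu(p^\perp),\nu(q^\perp)\le\theta$ such that $(pz_lq)$ is $M$-controlled, where $M$ depends only on $D$ and $\theta$.*

*Proof.* Take the decomposition above and put $\lambda=2c_1D/\theta$. Let $q_1$ and $p_1$ be the spectral projections for $[0,\lambda]$ of $(\sum a_l^*a_l)^{1/2}$ and $(\sum b_lb_l^*)^{1/2}$, respectively. Their complements have trace at most $\theta/2$. Both $\sum\|a_lq_1\|_2^2$ and $\sum\|p_1b_l\|_2^2$ are at most $\lambda c_1D$. So $y_l=p_1z_lq_1$ satisfies $\sum\|y_l\|_2^2\le D':=4\lambda c_1D$.

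Let $q_2$ and $p_2$ be the spectral projections for $[0,2D'/\theta]$ of $\sum y_l^*y_l$ and $\sum y_ly_l^*$. Take $p=p_1\wedge p_2$ and $q=q_1\wedge q_2$. ∎

Assume now that $\mathcal M$ is as in (a) and that $F_0\ne L_2$.

There is $c>0$ such that, for every $k$, the algebra $\mathcal M$ contains $k$ mutually orthogonal equivalent projections of trace $c/k$. If $\mathcal M$ has a type II summand, divide a fixed finite projection in it. Otherwise $\mathcal M$ has an atomless properly infinite summand, and any $c$ will do.

Since $F_0\ne L_2$, we have $\Delta(k,c/k)\to\infty$ along the powers of $2$. **Fix $k$ and $s=c/k$ such that $\kappa(k,s)<1/10$.** As $\mathcal M$ is atomless, it contains a copy of the algebra of $\mathbb M_k$-valued dyadic step functions on $(0,1)$, with trace $s\operatorname{Tr}\otimes\int$.

Let $n$ range over the powers of $2$, and let $\chi_1,\dots,\chi_n$ be the indicators of the dyadic intervals of length $1/n$. Constants below may depend on $E,F,T,S,k,s$, but never on $n$. Put
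$$X^n_{abl}=T(e_{ab}\otimes\chi_l),\qquad Y^n_{abl}=S(e_{ab}\otimes\chi_l).$$
For projections $p,q\in\mathcal N$ define
$$\beta_n(p,q)=\frac1{sk^2}\sum_{a,b,l}\langle pX^n_{abl}q,Y^n_{abl}\rangle.$$
This function is additive and normal in each variable, and $\beta_n(1,1)=1$ by (4).

### Step 1. The pairing does not escape

*There are $\rho>0$ and a finite projection $e$ such that, for all $n$,*
$$|\beta_n(p,q)|\le\tfrac1{10}\ \text{ if }\min(\nu(p),\nu(q))\le\rho,\qquad|\beta_n(e^\perp,e^\perp)|\le\tfrac1{10}.\tag{5}$$

Let $u_n=\sum_l\varepsilon_l\chi_l$ with independent random signs, let $b$ be uniform in $\{1,\dots,k\}$, and put
$$\Gamma_n=k^{-1/2}\sum_ag_a\,e_{ab}\otimes u_n,$$
with all the random variables independent. Then
$$s\beta_n(p,q)=\mathbb E\langle p(T\Gamma_n)q,S\Gamma_n\rangle.\tag{6}$$
Given $n_1,\dots,n_k$ and an independent uniform random permutation $\pi$, define
$$v(\lambda)=(\lambda\otimes1)\sum_je_{j,\pi(j)}\otimes u_{n_j}.$$
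The sum is a unitary in our subalgebra, so $v$ is a random $(k,s)$-grid. Its $j$-th Gaussian column has the law of $\Gamma_{n_j}$.

Put $h_n=\mathbb E[\mu(T\Gamma_n)\mu(S\Gamma_n)]$. By (6),
$$s|\beta_n(p,q)|\le\int_0^{\min(\nu(p),\nu(q))}h_n.$$
Suppose that no suitable $\rho$ exists. Then for every $t>0$ there are $n$ and $0<t'<t$ with $\int_{t'}^th_n>s/10$. Inductively we find disjoint intervals $I_1,\dots,I_k$ and levels $n_j$ with $\int_{I_j}h_{n_j}>s/10$. This contradicts the first assertion of Lemma 3.

Suppose that no suitable $e$ exists. Having chosen finite projections $p_i,q_i$ for $i<j$, let $e$ be their supremum, and choose $n_j$ with $|\beta_{n_j}(e^\perp,e^\perp)|>1/10$. By normality in each variable, there are finite $p_j,q_j\le e^\perp$ with $|\beta_{n_j}(p_j,q_j)|>1/10$. After $k$ steps, (6) contradicts the second assertion of Lemma 3. This proves (5).

### Step 2. Reduction to controlled sequences

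Fix $n$. We have $1=\beta_n(e,1)+\beta_n(e^\perp,e)+\beta_n(e^\perp,e^\perp)$. So one of the pairs $(p_0,q_0)\in\{(e,1),(e^\perp,e)\}$ satisfies $|\beta_n(p_0,q_0)|\ge9/20$.

By (1) and (4), all signed sums of each of the $2k^2$ sequences $(p_0X^n_{abl}q_0)_l$ and $(p_0Y^n_{abl}q_0)_l$ are bounded in $L_1$, uniformly in $n$. Apply Lemma 4 to each sequence with $\theta=\rho/(2k^2)$. Intersect all the resulting left projections with $p_0$, and all the right projections with $q_0$. This gives $p\le p_0$ and $q\le q_0$ with $\nu(p_0-p),\nu(q_0-q)\le\rho$. By (5),
$$|\beta_n(p,q)|\ge\tfrac9{20}-|\beta_n(p_0-p,q_0)|-|\beta_n(p,q_0-q)|\ge\tfrac14.$$
Hence, for some $a,b$, the operators $X_l=pX^n_{abl}q$ and $Y_l=pY^n_{abl}q$ satisfy
$$\Big|\sum_{l=1}^n\langle X_l,Y_l\rangle\Big|\ge\frac s4.\tag{7}$$

Identify $d\in\mathbb C^n$ with a step function on $(0,s)$ with steps of length $s/n$. There is $M\ge1$, independent of $n$, such that $(X_l)$ and $(Y_l)$ are $M$-controlled and
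$$\begin{aligned}
\Big\|\sum d_lX_l\Big\|_E&\le K\|d\|_F,&\quad\Big\|\sum d_lX_l\Big\|_1&\le M\|d\|_F,\\
\Big\|\sum d_lY_l\Big\|_{E'}&\le K\|d\|_{F'},&\Big\|\sum d_lY_l\Big\|_1&\le M\|d\|_{F'}.
\end{aligned}\tag{8}$$
The $L_1$ estimates follow from (1).

### Step 3. Small singular values contribute little

If both $\|\cdot\|_F$ and $\|\cdot\|_{F'}$ dominated the $L_2$-norm on dyadic step functions on $(0,s)$, duality would give $F_0=L_2$. By symmetry we may assume that $\|\cdot\|_F$ does not.

Choose $\gamma>0$ with $(M\gamma)^{1/2}(7M^3)^{1/4}\le s/8$. Fix a dyadic step function $f\ge0$ on $(0,s)$ with
$$\frac1s\int f^2=1,\qquad\|f\|_F\le\gamma,$$
and put $\eta=(\frac1s\int f^4)^{-1/2}$. From now on $n\ge2$ is large enough that $f\in\mathbb C^n$. Split
$$Y_l=U_l+W_l,\qquad U_l=Y_l1_{[0,\eta]}(|Y_l|).$$
The sequence $(U_l)$ is $M$-controlled, and $\|U_l\|_\infty\le\eta$.

Let $\xi_l=\varepsilon_lf_{\pi(l)}$, with independent random signs and an independent uniform permutation $\pi$ of $\{1,\dots,n\}$. The $\xi_l$ are orthonormal, $\mathbb E\xi_l^4=\eta^{-2}$, and $\mathbb E\xi_l^2\xi_m^2\le n/(n-1)\le2$ for $l\ne m$. Put $X=\sum\xi_lX_l$ and $U=\sum\xi_lU_l$.

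In the expansion of $\mathbb E\nu(U^*UU^*U)$ only terms with paired indices survive. Since $|\nu((U_l^*U_m)^2)|\le\nu(U_lU_l^*U_mU_m^*)$, we obtain
$$\mathbb E\|U\|_4^4\le\eta^{-2}\sum\|U_l\|_4^4+2\nu\Big(\big(\sum U_l^*U_l\big)^2\Big)+4\nu\Big(\big(\sum U_lU_l^*\big)^2\Big)\le7M^2.$$
Also $\mathbb E\|X\|_2^2\le M$, and $\mathbb E\|X\|_1\le M\gamma$ by (8). Hölder's inequality for the trace $\mathbb E\otimes\nu$ gives
$$\Big|\sum\langle X_l,U_l\rangle\Big|=|\mathbb E\langle X,U\rangle|\le(\mathbb E\|X\|_1)^{1/2}(\mathbb E\|X\|_2^2)^{1/4}(\mathbb E\|U\|_4^4)^{1/4}\le\frac s8.$$
Together with (7), this shows that
$$\sum_l|\langle X_l,W_l\rangle|\ge\frac s8.\tag{9}$$

### Step 4. Comparison of the norms

We have $|W_l|\le\eta^{-1}Y_l^*Y_l$ and $|W_l^*|\le\eta^{-1}Y_lY_l^*$. With $L=M/\eta$, it follows that
$$\sum|W_l|\le L,\qquad\sum|W_l^*|\le L,\qquad\sum\|W_l\|_1\le L.$$
Write $W_l=|W_l^*|^{1/2}w_l|W_l|^{1/2}$, where $w_l$ is a partial isometry. Factoring the sum as a row times a diagonal matrix times a column gives
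$$\Big\|\sum c_lW_l\Big\|_\infty\le L\max_l|c_l|.\tag{10}$$

Each term in (9) is at most $\|X_l\|_E\|Y_l\|_{E'}\le K^2s/n$. So at least $n/(16K^2)$ of the terms are at least $s/(16n)$. Put $\Lambda=32K^2(L+M)$. At most $n/(32K^2)$ indices satisfy $\|W_l\|_1+\|X_l\|_2^2>\Lambda/n$. Discarding them leaves a set $J$ with $|J|\ge n/(32K^2)$ such that, for $l\in J$,
$$|\langle X_l,W_l\rangle|\ge\frac s{16n},\qquad
\langle Y_l,W_l\rangle=\|W_l\|_2^2\ge\frac{|\langle X_l,W_l\rangle|^2}{\|X_l\|_2^2}\ge\frac{s^2}{256\Lambda n},\tag{11}$$
and $\|W_l\|_1\le\Lambda/n$.

By this last bound and (10), the map $c\mapsto\sum_{l\in J}c_lW_l$ has norm at most $C=\max(L,\Lambda/s)$ for both the $L_1$-norms and the $L_\infty$-norms. Hence $\mu(\sum_Jc_lW_l)\prec\prec C\mu(c)$.

Let $d,c\in\mathbb C^n$ be supported on $J$. For suitable unimodular scalars $\omega_l$, (11) and (8) give
$$\frac s{16n}\sum|d_lc_l|\le\operatorname{Ave}_\varepsilon\Big\langle\sum\varepsilon_ld_lX_l,\sum\varepsilon_l\omega_lc_lW_l\Big\rangle\le KC\|d\|_F\|c\|_{E'}.$$
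Taking the supremum over $c$ yields $\|d\|_E\le16KC\|d\|_F$. The same argument with $Y_l$ in place of $X_l$ yields $\|d\|_{E'}\lesssim\|d\|_{F'}$.

Every vector in $\mathbb C^n$ is a disjoint sum of at most $\lceil32K^2\rceil$ vectors whose supports can be permuted into $J$. So both estimates hold on all of $\mathbb C^n$, with constants independent of $n$. Therefore $E_0=F_0$. ∎

## 5. Proof of Theorem A(b) and Corollary B

Since $\mathcal M$ is not finite, it contains matrix units $(e_{ab})_{a,b\ge1}$ with $0<s=\tau(e_{11})<\infty$. We regard finite matrices as elements of $\mathcal M$. Assume that $F_\infty\ne\ell_2$. Then $\Delta(k,s)\to\infty$, and we fix $k$ with $\kappa=\kappa(k,s)<1/8$.

### Step 1. Localizing the pairing

Let $H_1,H_2,\dots$ be the real spans of successive blocks of $k$ coordinate vectors. Let $\xi$ and $\zeta$ be independent uniform unit vectors in $H_a$ and $H_b$, and define the measure
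$$dm_{ab}(t)=s^{-1}\,\mathbb E\big[\mu_t(T(\xi\zeta^*))\,\mu_t(S(\xi\zeta^*))\big]\,dt.$$
Its mass is at most $K^2$. By homogeneity, $m_{ab}$ is unchanged if either unit vector is replaced by a Gaussian vector with covariance $k^{-1}I$.

Regard these as measures on the compact space $[0,\infty]$, and write $\partial=\{0,\infty\}$. Pass to subsequences so that $m_{ab}\to m_a$ weak\* as $b\to\infty$ for every $a$, and $m_a\to m$ weak\* as $a\to\infty$.

We use the following observation. Suppose that $\lambda_i\to\lambda$ weak\* and $\lambda(\partial)>\kappa+\sup_i\lambda_i(\partial)$. Then there are distinct indices $i_1,\dots,i_k$ and disjoint open sets $I_j\subset(0,\infty)$ with $\lambda_{i_j}(I_j)>\kappa$. Indeed, for each compact $Q\subset(0,\infty)$ we have $\lambda_i((0,\infty)\setminus Q)>\kappa$ for large $i$. So the $I_j$ can be chosen inductively, each relatively compact in $(0,\infty)$.

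We claim that $m_a(\partial)\le\kappa$ for every $a$. Otherwise the observation gives $m_{ab_j}(I_j)>\kappa$ for $j\le k$. Let $(h_i)$ be the coordinate basis of $H_a$, and let $\zeta_j$ be a uniform unit vector in $H_{b_j}$. The random grid $v(e_{ij})=h_i\zeta_j^*$ then contradicts Lemma 3.

Next, $m(\partial)\le2\kappa$. Otherwise the observation gives $m_{a_j}(I_j)>\kappa$ for $j\le k$. Since the $I_j$ are open, a single $b$ satisfies $m_{a_jb}(I_j)>\kappa$ for all $j$. Now let $(h_i)$ be the coordinate basis of $H_b$, and let $\xi_j$ be a uniform unit vector in $H_{a_j}$. Transposition preserves singular values, so $v(e_{ij})=\xi_jh_i^*$ is a random grid. It again contradicts Lemma 3.

Choose $L>1$ so that the closed set $D=[0,1/L]\cup[L,\infty]$ has $m(D)<1/4$. Then $m_{ab}(D)<1/4$ for large $a$ and, given $a$, for large $b$. We can therefore choose orthonormal sequences $(\xi_i)$ and $(\zeta_i)$ such that $X_i=T(\xi_i\zeta_i^*)$ and $Y_i=S(\xi_i\zeta_i^*)$ satisfy
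$$\langle X_i,Y_i\rangle=s,\qquad\int_D\mu(X_i)\mu(Y_i)\le\frac s4,\tag{12}$$
$$\Big\|\sum d_iX_i\Big\|_E\le K\|d\|_{F,s},\qquad\Big\|\sum d_iY_i\Big\|_{E'}\le K\|d\|_{F',s}.\tag{13}$$

### Step 2. Finding disjoint corners

Since $F_\infty\ne\ell_2$, we may assume by symmetry that $\|\cdot\|_{F,s}$ does not dominate the $\ell_2$-norm. For every finite projection $e$ we then have
$$\|eX_i\|_1+\|X_ie\|_1\longrightarrow0.\tag{14}$$
To see this, recall that $L_1(\mathcal N)$ has cotype 2 [TJ]. If $\|eX_{i_j}\|_1$ were bounded below along a subsequence, (1) and (13) would give
$$|d|\lesssim\operatorname{Ave}_\varepsilon\Big\|\sum\varepsilon_jd_j\,eX_{i_j}\Big\|_1\lesssim\|d\|_{F,s}.$$
The same argument applies to $X_ie$.

Fix a finite projection $e$, and put $X_i'=e^\perp X_ie^\perp$ and $Y_i'=e^\perp Y_ie^\perp$. Then $X_i-X_i'=eX_i+e^\perp X_ie$. By (13), the numbers $\mu_{1/L}(X_i)$ and $\mu_{1/L}(Y_i)$ are bounded. If $Z$ is either of the two summands, (12) and (14) give
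$$|\langle Z,Y_i\rangle|\le\int_0^{1/L}\mu(X_i)\mu(Y_i)+\mu_{1/L}(Y_i)\|Z\|_1\le\frac s4+o(1).$$
Thus $|\langle X_i',Y_i'\rangle|\ge s/2-o(1)$. Using (12) once more,
$$L\,\mu_{1/L}(X_i')\,\mu_{1/L}(Y_i')\ge\int_{1/L}^L\mu(X_i')\mu(Y_i')\ge\frac s4-o(1).$$
Both factors on the left are bounded above independently of $e$. Hence there is $\delta>0$, independent of $e$, such that both exceed $\delta$ for all large $i$.

For such an $i$, choose a finite projection $q\le1_{(\delta,\infty)}(|X_i'|)$ with $\nu(q)\ge1/L$. Then $\mu(X_i'q)\ge\delta1_{(0,1/L)}$. Let $f$ be the supremum of $q$, the left support of $X_i'q$, and the two analogous projections for $Y_i'$. Then $f\le e^\perp$ is finite, and
$$\mu(fX_if)\ge\delta1_{(0,1/L)},\qquad\mu(fY_if)\ge\delta1_{(0,1/L)}.$$

By induction we obtain mutually orthogonal projections $f_j$ and increasing indices $i_j$ with these properties. In particular, $\nu(1)=\infty$. By (2) and (13),
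$$\delta\|d\|_{E,1/L}\le\Big\|\sum d_jf_jX_{i_j}f_j\Big\|_E\le K\|d\|_{F,s}.$$
Likewise $\delta\|d\|_{E',1/L}\le K\|d\|_{F',s}$. Since dilations are bounded, $E_\infty=F_\infty$. ∎

**Proof of Corollary B.** Apply Theorem A in both directions. If both algebras satisfy (a), then $F_0\in\{L_2,E_0\}$ and $E_0\in\{L_2,F_0\}$, so $E_0=F_0$. In the same way, $E_\infty=F_\infty$ if both satisfy (b). If one algebra has finite trace and the other is not finite, (b) shows that the sequence space belonging to the latter is $\ell_2$. Finally, if $\mathcal M$ is a type $\mathrm I_\infty$ factor, we may replace $E_0$ by $L_2$ without changing $E(\mathcal M)$. For $\mathcal N$ of type II, (a) then gives $F_0=L_2$. These statements cover all the assertions. ∎

## 6. Proof of Theorem C

Corollary B gives uniqueness when $\mathcal M$ is not of type I. For the converse we use two results of Pełczyński; see [P] and [LT, Vol. I, §2.a and Theorem 2.d.10].

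* There is a space $U$ with a normalized 1-unconditional basis $(u_r)$ in which every space with an unconditional basis embeds complementably.
* If $X$ and $Z$ embed complementably in each other, and $Z\simeq\ell_p(Z)$ for some $1\le p\le\infty$, then $X\simeq Z$.

Consequently, every space with an unconditional basis that contains a complemented copy of $U$ is isomorphic to $\ell_2(U)$. We construct such spaces by adapting to $\mathcal M$ the classical interpolation construction of symmetric structures on $U$ [LT].

Let $\mathcal M$ be of type I. It is a direct sum of algebras $\mathbb M_n\otimes L_\infty(0,1)$, with $n$ ranging over a subset of $\mathbb N$. Let $z_N$ be the central projection onto the summands with $n\le N$. The products of matrix units and Haar functions form an orthogonal basis $(b_\alpha)$ of $L_2(\mathcal M)$.

Let $H$ be any operator that changes the signs of the $b_\alpha$. It is unitary on $L_2$. Since the Haar system is unconditional in $L_4$, we also have $\|Hx\|_4\le C_N\|x\|_\infty$ for $x\in z_N\mathcal M$, with $C_N$ independent of $H$.

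Consider the norms $\omega_t(x)=(\int_0^t\mu(x)^2)^{1/2}$. Given $s\in(0,1]$, choose $N$ with $\tau(z_N^\perp)\le s$. Write
$$x=z_N^\perp x+z_Nxp+z_Nxp^\perp,\qquad p=1_{(\mu_s(x),\infty)}(|x|).$$
The first two terms have $L_2$-norm at most $\omega_s(x)$. The third has operator norm at most $s^{-1/2}\omega_s(x)$. As $\omega_t\le t^{1/4}\|\cdot\|_4$, we get
$$\omega_t(Hx)\le(2+C_Nt^{1/4}s^{-1/2})\,\omega_s(x).$$
We can therefore choose $1=t_0>t_1>\cdots$ such that
$$t_{j+1}\le t_j/256,\qquad\omega_{t_{j+1}}(Hx)\le3\,\omega_{t_j}(x)\quad\text{for all }H,x.$$

Define
$$N_i(x)=\sum_{j\ge0}4^j2^{-|j-i|}\,\omega_{t_j}(x).$$
Successive weights in this sum have ratio $2$ or $8$, so $N_i(Hx)\le25N_i(x)$.

Choose mutually orthogonal projections $p_l$, $l\ge1$, with $\tau(p_l)=t_l$. Put $p_0=1$ and $y_l=4^{-l}t_l^{-1/2}p_l$. Then $\omega_{t_j}(y_l)\le4^{-l}\min(1,16^{l-j})$, with equality for $j\le l$. Summing geometric series gives
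$$N_l(y_l)\ge1,\qquad N_i(y_l)\le3\cdot2^{-|i-l|}.\tag{15}$$

For an infinite set $I=\{i_1<i_2<\cdots\}\subset\{2,4,8,\dots\}$, put
$$\|x\|_I=\sup_m\Big\|\sum_{r\le m}N_{i_r}(x)\,u_r\Big\|_U.$$
On functions on $(0,1)$, this is a symmetric function norm with the Fatou property. By (15), $\|p_l\|_I\le9\cdot4^lt_l^{1/2}\le9\cdot4^{-l}$. So the closure $E^I$ of $L_\infty(0,1)$ in this norm is a separable symmetric space.

Every element of $\mathcal M$ is a limit in measure of a uniformly bounded sequence from the span of the $b_\alpha$. Since $\phi_{E^I}(0+)=0$, this span is dense in $E^I(\mathcal M)$. The estimate $\|Hx\|_I\le25\|x\|_I$ now shows that $(b_\alpha)$ is an unconditional basis of $E^I(\mathcal M)$.

For finitely supported scalars $(a_m)$, monotonicity and (15) give
$$|a_r|\le N_{i_r}\Big(\sum_ma_my_{i_m}\Big)\le3|a_r|+3\|a\|_\infty\sum_{m\ne r}2^{-|i_m-i_r|}.$$
The double sum $\sum_r\sum_{m\ne r}2^{-|i_m-i_r|}$ is finite, so $(y_{i_r})$ is equivalent to $(u_r)$. Its closed span is the range of the contractive projection
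$$x\mapsto\sum_{l\in I}t_l^{-1}\tau(xp_l)\,p_l.$$
Thus $E^I(\mathcal M)\simeq\ell_2(U)$ for every $I$.

Suppose that $I\setminus I'$ is infinite. Along $l\in I\setminus I'$, (15) gives $\|y_l\|_I\ge1$ and $\|y_l\|_{I'}\to0$. Hence $E^I\ne E^{I'}$. An almost disjoint family of continuum many sets $I$ completes the proof. ∎

## 7. Proof of Proposition D

For $w\in\{1/3,2/3\}^{\mathbb N}$ put $\varphi_j=2^{-(w_1+\dots+w_j)}$, with $\varphi_0=1$. Define the Marcinkiewicz space $M_w$ on $(0,1)$ by
$$\|x\|_w=\sup_{j\ge0}Q_j(x),\qquad Q_j(x)=2^j\varphi_j\int_0^{2^{-j}}\mu(x).$$
For a word $v$ of finite length $n$, let $X_v$ be $\mathbb M_{2^n}$ with its normalized trace and the analogous norm, the supremum being over $0\le j\le n$. Let $Z$ be the $\ell_\infty$-sum of all the $X_v$, each repeated infinitely often. Then $Z\simeq\ell_\infty(Z)$. We show that $M_w(\mathcal R)\simeq Z$ whenever $w$ contains every finite word.

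Let $\mathcal E_n$ be the conditional expectations onto the standard subalgebras $\mathbb M_{2^n}$ of $\mathcal R$. The map $x\mapsto(\mathcal E_nx)_n$ is a contraction from $M_w(\mathcal R)$ to the $\ell_\infty$-sum of the spaces $X_{(w_1,\dots,w_n)}$. Since $\mu_t(x)\lesssim t^{-2/3}\|x\|_w$, the unit ball of $M_w(\mathcal R)$ is a closed bounded convex subset of $L_{4/3}(\mathcal R)$, and so is weakly compact there. Weak limits along a free ultrafilter give a contractive left inverse. Thus $M_w(\mathcal R)$ embeds complementably in $Z$.

Conversely, list the summands of $Z$ as $X_{v_m}$, where $v_m$ has length $n_m$. Choose disjoint increasing integer intervals $J_m=[j_m,j_m+n_m]$, with $j_1\ge1$, such that $v_m=(w_{j_m+1},\dots,w_{j_m+n_m})$. Take mutually orthogonal projections $p_m$ of trace $2^{-j_m}$ and unital embeddings $\iota_m:\mathbb M_{2^{n_m}}\to p_m\mathcal Rp_m$.

Put $V_m=\varphi_{j_m}^{-1}\iota_m$. The numbers $Q_j(V_mx)$ for $j\in J_m$ are exactly those defining $\|x\|_{X_{v_m}}$. Each step away from $J_m$ multiplies $Q_j(V_mx)$ by at most $2^{-1/3}$. Hence $V_m$ is an isometry, and
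$$Q_j(V_mx)\le2^{-\operatorname{dist}(j,J_m)/3}\|x\|_{X_{v_m}}.$$
So $(x_m)\mapsto\sum V_mx_m$, with the sum converging in $L_1$, is bounded from $Z$ to $M_w(\mathcal R)$. It has a contractive left inverse, whose $m$-th coordinate is $V_m^{-1}$ applied to the conditional expectation of $p_mxp_m$ onto the range of $\iota_m$. By the decomposition principle, $M_w(\mathcal R)\simeq Z$.

Finally, $\|1_{(0,2^{-j})}\|_w=\varphi_j$, so sequences with different asymptotic means give different spaces. For each $\theta\in(1/3,2/3)$, almost every sequence of independent, identically distributed letters with mean $\theta$ contains every finite word and has asymptotic mean $\theta$. This gives continuum many spaces. ∎
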